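\documentclass[12pt]{article}
\usepackage{natbib,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\sign}{sign}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1}\quad}

\title{Chow Mosaic: Recovering a Halfspace from Its\\
Bivariate Marginals in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A halfspace on $\{-1,1\}^n$ is determined by the univariate marginal of its
output and the bivariate marginals of its output with each input. Recovering it
from these tables is the Chow parameters problem. We give a deterministic
algorithm that attains error $\epsilon$ in time polynomial in $n$ and
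$1/\epsilon$, answering a question of De, Diakonikolas, Feldman and Servedio.
As in {\em Bayesian mosaic}, each table is computed separately, at a cost
governed by the number of distinct values of a discrete variable. We bound this
number by showing that if some value is taken by a fraction $\rho$ of the subset
sums of a real vector, then there are at most $\rho^{-25}$ distinct subset sums.
We also show that accuracy $\epsilon^{O(\log\log(1/\epsilon))}$ in the tables
determines a halfspace to error $\epsilon$ among all bounded functions, and that
every halfspace is $\epsilon$-close to one with integer weights of norm
$\sqrt n\,(1/\epsilon)^{O(\log\log(1/\epsilon))}$. In both statements the order
of the exponent is optimal.
\end{abstract}

\section{INTRODUCTION}

Binary responses are often described by thresholding a weighted sum of binary
inputs. Such a rule is called a halfspace in learning theory, a threshold gate
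in circuit design and a weighted voting game in social choice.
\citet{chow} proved that, for uniformly distributed inputs, a halfspace is
determined by $n+1$ numbers: the mean of the response and its correlation with
each input. These {\em Chow parameters} are all that a learner can estimate when
it sees one input per observation \citep{birk}. For a voting game, the
correlations are the Banzhaf indices of the voters.

Chow's proof does not say how to find the weights, and exact versions of this
inverse problem are NP-hard \citep{dp}. One therefore asks for a halfspace that
disagrees with the target on at most a fraction $\epsilon$ of the inputs. The
first algorithm polynomial in $n$ is due to \citet{os}, and its running time is
doubly exponential in a power of $1/\epsilon$. The best bound known to us is
$\tilde O(n^2)(1/\epsilon)^{O(\log^2(1/\epsilon))}$, due to \citet{ddfs}, who
asked whether time polynomial in $n$ and $1/\epsilon$ is possible.

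These algorithms match the Chow parameters approximately and then appeal to a
stability theorem, an approach that goes back to \citet{goldberg} and
\citet{servedio}. \citet{ddfs} showed that accuracy
$\epsilon^{O(\log^2(1/\epsilon))}$ suffices, and left the optimal accuracy open.
The examples of \citet{hastad} show that it is not polynomial in $\epsilon$.
Hence no stability theorem can make this approach run in polynomial time, as
long as the parameters of a candidate are estimated by sampling.

Our computational strategy resembles that of {\em Bayesian mosaic} \citep{wd}. That
method fits a latent variable model through univariate and bivariate marginals,
which are handled separately. It evaluates each marginal by pooling equal
values, so that the cost is set by the number of distinct values, and this number
is then bounded by a probabilistic argument. We work with the
weighted sum behind a candidate halfspace. The sum is rounded more and more
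finely until it stops concentrating near zero, and the marginals of the rounded
halfspace are computed {\em exactly} by pooling. They either certify that this
halfspace is accurate or supply a cutting plane. We call the procedure
{\em Chow mosaic}.

The main work is to show that a concentrated sum has few distinct values.
\citet{npsw} raised this question in their work on bin packing. If one value is
taken by a fraction $\rho$ of the subset sums, the best bound known to us on the
number of distinct sums is $\exp\{O(\sqrt{n\log(1/\rho)})\}$ \citep{jss}. We
prove the bound $\rho^{-25}$, which yields the polynomial running time. By a
separate argument we determine the optimal accuracy in the stability theorem, up
to the constant in the exponent.

We describe the algorithm in \S\ref{sec:method} and state the results in
\S\ref{sec:theory}. Two illustrations follow in \S\ref{sec:examples}. All proofs
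are in the appendix.

\section{Chow Mosaic}\label{sec:method}

After fixing notation and recalling the model, we define the step that examines
one candidate weight vector. We then place this step inside the ellipsoid
method, and finally discuss marginals that are estimated from data.

\subsection{Notations}

Let $N=n+1$. We write $x=(1,x_1,\ldots,x_n)^\top$, where $x_1,\ldots,x_n$ are
independent and uniform on $\{-1,1\}$. Vectors in $\R^N$ are indexed from $0$,
and $\|\cdot\|$ is the Euclidean norm. We set $\sign(0)=1$. For a real vector
$u=(u_1,\ldots,u_n)$, let
\[
\kappa(u)=\#\Big\{\sum_{i\in J}u_i: J\subseteq\{1,\ldots,n\}\Big\},\qquad
\rho(u)=\max_{y}\,2^{-n}\,\#\Big\{J:\sum_{i\in J}u_i=y\Big\}.
\]
For any $u_0$, these are also the number of distinct values and the largest atom
of $u_0+\sum_iu_ix_i$. Logarithms are natural. Throughout, $0<\epsilon<1/10$ and
\[
\Psi(\epsilon)=(1/\epsilon)^{\log\log(1/\epsilon)}.
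\]

\subsection{Linear Threshold Model}

A halfspace is a function $f(x)=\sign(w^\top x)$ with $w\in\R^N$. For a function
$g$ with values in $[-1,1]$, its Chow vector is
\[
\chi(g)=\E\{g(x)\,x\}\in\R^N.
\]
Think of $g(x)$ as the conditional mean of a binary response. The coordinate
$\chi_0(g)$ fixes the univariate marginal of the response. Given $\chi_0(g)$,
the coordinate $\chi_i(g)$ fixes the bivariate marginal of the response and
$x_i$. In the terminology of \citet{wd}, $\chi_0$ is a {\em knot} and
$\chi_1,\ldots,\chi_n$ are {\em tiles}.

We are given $c=\chi(f)$ for an unknown halfspace $f$. Its coordinates are
multiples of $2^{-n}$, so the input has $O(n^2)$ bits. We seek a halfspace $g$
with $\Pr(f\ne g)\le\epsilon$.

\subsection{Definition of the Mosaic Step}

\begin{dfn}\label{def:step}
Given $c$, $\epsilon$ and a rational vector $w\in\R^N$, the mosaic step proceeds
as follows.
\begin{itemize}
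\item[i)] Clear denominators to obtain a positive multiple $z\in\Z^N$ of $w$.
Let $k_0\ge0$ be the least integer with $2^{k_0}>2\|z\|_\infty$. For
$0\le k\le k_0$, round each coordinate of $z/2^k$ to a nearest integer, call the
result $u^{(k)}$, and put $S_k=u^{(k)\top}x$.
\item[ii)] For $k=k_0,k_0-1,\ldots$, tabulate the distribution of $S_k$. Stop at
the first $k$ for which $\Pr(|S_k|\le N)\le\epsilon/2$ or $k=0$.
\item[iii)] For this $k$, put $g=\sign(S_k)$ and compute $a=c-\chi(g)$ exactly.
\item[iv)] If $a=0$ or $a^\top w>0$, accept $g$. Otherwise return $a$ as a cut.
\end{itemize}
\end{dfn}

A distribution is tabulated as a sorted list of its distinct values and their
probabilities. Adding an independent term $u_ix_i$ amounts to merging two
shifted copies of the list and pooling equal values. The knot is read from the
table of $S_k$. For tile $i$, write $u=u^{(k)}$, tabulate
$S_k^{-i}=S_k-u_ix_i$, and use
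\begin{equation}\label{eq:tile}
\chi_i(g)=\tfrac12\E\sign(S_k^{-i}+u_i)-\tfrac12\E\sign(S_k^{-i}-u_i).
\end{equation}
The $n$ tiles can be computed in parallel.

\subsection{Reconstructing the Halfspace}\label{ssec:ellipsoid}

We use the central-cut ellipsoid method in the following form
\citep[Theorem 3.2.1]{gls}. Let $\mathcal K\subseteq[-1,1]^N$ be closed and
convex, and let $t$ be a positive integer. Suppose that every rational query $w$
is answered by a nonzero rational vector $a$ such that $a^\top v\ge a^\top w$
for all $v\in\mathcal K$. Then the method produces an ellipsoid of volume at
most $2^{-t}$ that contains $\mathcal K$. Its running time, including the number
and bit lengths of its queries, is polynomial in $N$, $t$ and the bit length of
the answers.

{\em Chow mosaic} runs this method with $t=2N^3$ and answers each query by the
mosaic step. It halts as soon as a halfspace is accepted, and outputs the integer
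weights of that halfspace.

\subsection{Handling Estimated Marginals}\label{ssec:estimated}

Suppose that only an estimate $\hat c$ with $\|\hat c-c\|\le\delta$ is
available. Tables estimated separately need not be compatible with any response
function. As in the correction step of \citet{wd}, one can project $\hat c$ onto
the feasible set, which here is the convex set $\{\chi(g):|g|\le1\}$. The
projection is again within $\delta$ of $c$.

An approximate version of this step is available from \citet{ddfs}. Given such a
$\hat c$ and $\delta$, their randomized algorithm takes time
$\tilde O(n^2)\delta^{-O(1)}$ and, with probability at least $0.9$, returns an
affine function truncated to $[-1,1]$ whose Chow vector is within $O(\delta)$ of
$c$. In \S\ref{ssec:stability} we determine how small $\delta$ must be for this
guarantee to imply closeness to $f$.

\section{Theoretical Analysis}\label{sec:theory}

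We first bound the number of distinct values of a concentrated sum. We then
deduce that {\em Chow mosaic} is correct and runs in polynomial time. The last
subsection, which is independent of the first two, treats stability.

\subsection{Cardinality of a Concentrated Sum}

\begin{theorem}\label{thm:card}
For every $n$ and every $u\in\R^n$, we have $\kappa(u)\le\rho(u)^{-25}$.
\end{theorem}

Since $\kappa(u)\ge1/\rho(u)$, the two quantities are polynomially related,
uniformly in $n$. In the parametrization of \citet{jss}, $\rho(u)\ge2^{-\gamma n}$
implies $\kappa(u)\le2^{25\gamma n}$, where their bound is
$2^{O(\sqrt\gamma\,n)}$.

The proof builds one probability distribution that gives every subset sum mass
at least $\rho^{25}$. We repeatedly discard a random half of the weights and
double the rest. This writes any subset sum as a series of randomly signed sums,
one at each scale. The price of a scale is proportional to the gain in
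concentration from discarding half of its weights, so the prices telescope.

\subsection{Correctness \& Computational Complexity}

Let
\[
\mathcal K=\{v\in[-1,1]^N: f(x)\,v^\top x\ge0\mbox{ for all }x\}.
\]

\begin{lemma}\label{lem:step}
Suppose that $c=\chi(f)$ for a halfspace $f$. For every rational $w$, the mosaic
step has the following properties.
\begin{itemize}
\item[i)] If it accepts $g$, then $\Pr(f\ne g)\le\epsilon$.
\item[ii)] If it returns a cut $a$, then $a\ne0$ and $a^\top v\ge a^\top w$ for
all $v\in\mathcal K$.
\item[iii)] Every distribution that it tabulates has at most
$(8N/\epsilon)^{25}$ distinct values.
\end{itemize}
\end{lemma}

\begin{theorem}\label{thm:main}
Given $\epsilon$ and the Chow vector of any halfspace $f$ on $\{-1,1\}^n$, Chow
mosaic outputs a halfspace $g$ with $\Pr(f\ne g)\le\epsilon$. It is deterministic
and runs in time polynomial in $n$ and $1/\epsilon$.
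\end{theorem}

No assumption is made on the size of the weights of $f$. The rounded weights
$u^{(k)}$ may themselves be exponentially large, so the range of $S_k$ gives no
useful bound on the cost. The number of values that $S_k$ actually takes is what
remains polynomial.

\subsection{Stability \& Low-Weight Approximation}\label{ssec:stability}

The next lemma says that every halfspace has an approximate representation with
a large margin. We write $t_+=\max(t,0)$.

\begin{lemma}\label{lem:margin}
There is an absolute constant $C$ such that, for every halfspace $f$, some
$v\in\R^N$ satisfies
\[
\|v\|\le\Psi(\epsilon)^C,\qquad \E\{1-f(x)\,v^\top x\}_+\le\epsilon .
\]
\end{lemma}

\begin{theorem}\label{thm:stable}
There is an absolute constant $C$ such that the following hold for every
halfspace $f$ on $\{-1,1\}^n$.
\begin{itemize}
\item[i)] If $|g|\le1$ and $\|\chi(f)-\chi(g)\|\le\Psi(\epsilon)^{-C}$, then
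$\E|f-g|\le\epsilon$.
\item[ii)] Some $u\in\Z^N$ with $\|u\|\le\sqrt n\,\Psi(\epsilon)^C$ satisfies
$\Pr\{f(x)\ne\sign(u^\top x)\}\le\epsilon$.
\end{itemize}
Both statements become false if $C$ is replaced by a sufficiently small positive
constant.
\end{theorem}

\citet{ddfs} proved i) and ii) with the exponent $\log^2(1/\epsilon)$ in place of
$\log\log(1/\epsilon)$. The last assertion is a known consequence of
\citet{hastad}, and we include its short derivation. Part i) closes the gap
between these bounds for stability, and part ii) closes it for the
approximation problem of \citet{servedio}.

\begin{corollary}\label{coro:sample}
Suppose that each observation reveals $f(x)$ and one coordinate of $x$, chosen in
advance by the learner. Then a halfspace with error at most $\epsilon$ can be
found, with probability at least $0.8$, using
$\tilde O(n^2)\Psi(\epsilon)^{O(1)}$ observations and time.
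\end{corollary}

Theorem~\ref{thm:main} does not conflict with the optimality in
Theorem~\ref{thm:stable}. It uses the exact Chow vector, and it never estimates a
marginal by sampling.

\section{Examples}\label{sec:examples}

The polynomial in Theorem~\ref{thm:main} has high degree, and we make no claim
about practical performance. The following examples can be checked by hand.

\subsection{Equal and Geometric Weights}

For $u_i=2^i$ we have $\kappa=2^n=1/\rho$. For $u_i=1$ we have $\kappa=n+1$,
while $\rho$ has order $n^{-1/2}$. The best exponent in Theorem~\ref{thm:card}
therefore lies between $2$ and $25$. We do not determine it.

\subsection{A Single Cut}

Let $n=2$ and $f=\sign(-1+x_1+x_2)$, so that $c=(-1,1,1)^\top/2$. On the query
$w=(0,1,0)^\top$, the mosaic step stops at $k=0$ with $g=x_1$. It finds
$a=(-1,-1,1)^\top/2$ and $a^\top w=-1/2$. The resulting constraint
$a^\top v\ge0$ reads $v_0+v_1-v_2\le0$. This is the constraint imposed by the
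only input on which $f$ and $g$ disagree, obtained here from the marginals alone.

\appendix
\section{Proofs}

\subsection{Inequalities for Compound Poisson Laws}

Let $\mu$ be a finitely supported nonnegative measure on $\Z$. Let $p_\mu$ be the
mass function of $\sum_j j(P_j-P_j')$, where the $P_j$ and $P_j'$ are independent
Poisson variables with mean $\mu(j)/2$. Integrals below are with respect to the
uniform probability measure on $\R/2\pi\Z$. Then
\[
p_\mu(y)=\int\cos(y\theta)\,\varphi_\mu(\theta)\,d\theta,\qquad
\varphi_\mu(\theta)=\exp\Big\{-\sum_j\mu(j)(1-\cos j\theta)\Big\},
\]
and $p_{\mu+\nu}$ is the convolution of $p_\mu$ and $p_\nu$. Define
\[
\Lambda(\mu)=-\log p_\mu(0),\qquad r_\mu(y)=p_\mu(y)/p_\mu(0),\qquad
d_\mu(y)=-\log r_\mu(y)\in[0,\infty].
\]
Note that $r_\mu(y)$ is the mean of $\cos y\theta$ under the density
$\varphi_\mu/p_\mu(0)$. Write $D\mu$ for the image of $\mu$ under $j\mapsto2j$.
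Then $\Lambda(D\mu)=\Lambda(\mu)$ and $d_{D\mu}(2y)=d_\mu(y)$.

Part i) of the next lemma is due to \citet{rs} for Gaussians on lattices, and was
extended to these laws by \citet{price}. Part ii) is an analogue of the
monotonicity results of \citet{rs}. We give direct proofs, using the change of
variables of \citet{ginibre}.

\begin{lemma}\label{lem:poisson}
For all such measures $\mu,\nu,\tau$ and all integers $y,y'$:
\begin{itemize}
\item[i)] $d_\mu(y+y')+d_\mu(y-y')\le2d_\mu(y)+2d_\mu(y')$.
\item[ii)] $d_{\mu+\nu}(y+y')\le d_\mu(y)+d_\nu(y')$. In particular,
$r_{\mu+\nu}(y)\ge r_\mu(y)$.
\item[iii)] $\Lambda(\nu)\le\Lambda(\mu)+\sum_j\{\nu(j)-\mu(j)\}\{1-r_\mu(j)\}$.
\item[iv)] If $\mu\le\nu$, then
$\Lambda(\nu+\tau)-\Lambda(\nu)\le\Lambda(\mu+\tau)-\Lambda(\mu)$.
\end{itemize}
\end{lemma}

\begin{proof}
For i), consider the kernel
\[
H(\alpha,\beta)=\varphi_\mu(\alpha+\beta)\varphi_\mu(\alpha-\beta)
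=e^{-2\mu(\Z)}\exp\Big\{2\sum_j\mu(j)\cos j\alpha\,\cos j\beta\Big\}.
\]
It is even in each variable. It is also positive semidefinite, since expanding
the exponential writes it as a nonnegative combination of products
$h(\alpha)h(\beta)$. Put
\[
\langle s,t\rangle=\iint\cos(s\alpha)\cos(t\beta)H(\alpha,\beta)\,d\alpha\,d\beta .
\]
The map $(\alpha,\beta)\mapsto(\alpha+\beta,\alpha-\beta)$ preserves the uniform
measure on the torus. Hence
\[
p_\mu(y)p_\mu(y')=\iint e^{i(y+y')\alpha+i(y-y')\beta}H(\alpha,\beta)
\,d\alpha\,d\beta=\langle y+y',y-y'\rangle .
\]
Taking $y'=0$ gives $\langle s,s\rangle=p_\mu(s)p_\mu(0)$. The Cauchy--Schwarz
inequality now yields
\begin{equation}\label{eq:cs}
p_\mu(y)^2p_\mu(y')^2\le p_\mu(y+y')\,p_\mu(y-y')\,p_\mu(0)^2,
\end{equation}
which is i).

For ii), write $p_{\mu+\nu}(y+y')=\sum_sp_\mu(y+s)p_\nu(y'-s)$ and average the
terms for $s$ and $-s$. The arithmetic-geometric mean inequality and
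(\ref{eq:cs}) give
\begin{align*}
p_{\mu+\nu}(y+y')
&\ge\sum_s\{p_\mu(y+s)p_\mu(y-s)p_\nu(y'+s)p_\nu(y'-s)\}^{1/2}\\
&\ge r_\mu(y)r_\nu(y')\sum_sp_\mu(s)p_\nu(s)
=r_\mu(y)r_\nu(y')\,p_{\mu+\nu}(0).
\end{align*}

For iii), the ratio $p_\nu(0)/p_\mu(0)$ is the mean of
$\varphi_\nu/\varphi_\mu$ under the density $\varphi_\mu/p_\mu(0)$. Apply
Jensen's inequality to its logarithm.

For iv), differentiation under the integral gives
\[
\Lambda(\mu+\tau)-\Lambda(\mu)=\int_0^1\sum_j\tau(j)\{1-r_{\mu+t\tau}(j)\}\,dt .
\]
By ii), the integrand does not increase when $\mu$ is replaced by $\nu$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:card}}

The subset sums of $u$ form a finite subset of a finite-dimensional vector space
over $\mathbb Q$. Some $\mathbb Q$-valued linear functional is injective on this
set. Applying it and clearing denominators changes neither $\kappa$ nor $\rho$,
so we may assume $u\in\Z^n$. The proof has five steps.

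\step{1} We construct a random compound Poisson law. Let $\sigma_{ij}$, for
$1\le i\le n$ and $j\ge0$, be independent uniform signs. Set
\[
I_0=\{1,\ldots,n\},\qquad I_{j+1}=\{i\in I_j:\sigma_{ij}=1\},\qquad
\mu_j=\frac14\sum_{i\in I_j}\delta_{u_i},
\]
where $\delta_y$ is the unit mass at $y$. Almost surely $I_j$ is empty for all
large $j$. Put $\nu_j=0$ for those $j$, and define the remaining $\nu_j$ by
\[
\nu_j=\mu_j+D\nu_{j+1}.
\]
Let $\Lambda_0=\Lambda(\mu_0)$, which is not random. Fourier inversion and the
bound $|\cos(t/2)|\le\exp\{-(1-\cos t)/4\}$ give
\begin{equation}\label{eq:rho}
\rho(u)\le\int\prod_{i=1}^n|\cos(u_i\theta/2)|\,d\theta
\le p_{\mu_0}(0)=e^{-\Lambda_0}.
\end{equation}

\step{2} For $i\in I_j$ put $s_{ij}=1-r_{\mu_j}(u_i)\ge0$, and let
$s_j=\sum_{i\in I_j}s_{ij}$. These quantities depend only on $I_j$.
Lemma~\ref{lem:poisson} iii) gives
\[
\Lambda(\mu_{j+1})\le\Lambda(\mu_j)-\frac14\sum_{i\in I_j\setminus I_{j+1}}s_{ij}.
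\]
Given $I_j$, each of its elements is discarded with probability $1/2$. Hence
$\E s_j\le8\{\E\Lambda(\mu_j)-\E\Lambda(\mu_{j+1})\}$. Since $\Lambda\ge0$,
\begin{equation}\label{eq:budget}
\sum_{j\ge0}\E s_j\le8\Lambda_0 .
\end{equation}

\step{3} We bound $\Lambda(\nu_0)$. We have $D\mu_{j+1}\le D\nu_{j+1}$, and $D$
preserves $\Lambda$. Parts iv) and iii) of Lemma~\ref{lem:poisson} therefore give
\begin{align*}
\Lambda(\nu_j)-\Lambda(\nu_{j+1})
&=\Lambda(D\nu_{j+1}+\mu_j)-\Lambda(D\nu_{j+1})\\
&\le\Lambda(D\mu_{j+1}+\mu_j)-\Lambda(\mu_{j+1})\\
&\le\Lambda(\mu_j)-\Lambda(\mu_{j+1})
+\frac14\sum_{i\in I_{j+1}}\{1-r_{\mu_j}(2u_i)\}.
\end{align*}
As $1-\cos2t\le4(1-\cos t)$, the last term is at most
$\sum_{i\in I_{j+1}}s_{ij}$, whose expectation is $\E s_j/2$. Summing over $j$
and using (\ref{eq:budget}),
\begin{equation}\label{eq:center}
\E\Lambda(\nu_0)\le\Lambda_0+4\Lambda_0=5\Lambda_0 .
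\end{equation}

\step{4} Fix a subset sum $y=\sum_{i\in J}u_i$. We bound $d_{\nu_0}(y)$. Put
$y_j=\sum_{i\in J\cap I_j}u_i$, so that $y_0=y$ and
\[
y_j-2y_{j+1}=-\sum_{i\in J\cap I_j}\sigma_{ij}u_i .
\]
Lemma~\ref{lem:poisson} ii) gives
$d_{\nu_j}(y_j)\le d_{\mu_j}(y_j-2y_{j+1})+d_{\nu_{j+1}}(y_{j+1})$. Iterating,
\begin{equation}\label{eq:chain}
d_{\nu_0}(y)\le\sum_{j\ge0}d_{\mu_j}\Big(\sum_{i\in J\cap I_j}\sigma_{ij}u_i\Big).
\end{equation}
Given $I_j$, the measure $\mu_j$ is fixed and the signs $\sigma_{ij}$ are
independent and uniform. Applying Lemma~\ref{lem:poisson} i) to one sign at a
time, the conditional mean of the $j$th term in (\ref{eq:chain}) is at most
$\sum_{i\in I_j}d_{\mu_j}(u_i)$.

Let $i\in I_j$. If $u_i=0$, then $r_{\mu_j}(u_i)=1$. Otherwise, use
$\mu_j\ge\delta_{u_i}/4$ and Lemma~\ref{lem:poisson} ii). With $P$ and $P'$
independent Poisson variables of mean $1/8$,
\[
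r_{\mu_j}(u_i)\ge\frac{\Pr(P-P'=1)}{\Pr(P-P'=0)}
\ge\frac{1/8}{\sum_{m\ge0}64^{-m}/(m!)^2}\ge\frac{e^{-1/64}}8>\frac19 .
\]
By convexity, $-\log r\le\frac98(\log9)(1-r)\le\frac52(1-r)$ on $[1/9,1]$. Thus
$d_{\mu_j}(u_i)\le\frac52s_{ij}$ in either case. Combining this with
(\ref{eq:chain}) and (\ref{eq:budget}),
\begin{equation}\label{eq:shift}
\E d_{\nu_0}(y)\le\frac52\sum_{j\ge0}\E s_j\le20\Lambda_0 .
\end{equation}

\step{5} We have $-\log p_{\nu_0}(y)=\Lambda(\nu_0)+d_{\nu_0}(y)$. Jensen's
inequality, together with (\ref{eq:center}), (\ref{eq:shift}) and
(\ref{eq:rho}), gives
\[
\E p_{\nu_0}(y)\ge e^{-25\Lambda_0}\ge\rho(u)^{25}
\]
for every subset sum $y$. The random measure $\nu_0$ does not depend on $y$, so
the left side is a probability mass function in $y$. Summing over the distinct
subset sums gives $\kappa(u)\rho(u)^{25}\le1$. \qed

\subsection{Proof of Lemma~\ref{lem:step}}

We first recall the classical weight bound of \citet{muroga}. After a small
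shift of the threshold and a rescaling, $f$ has a representation with
$f(x)v^\top x\ge1$ for all $x$. The polyhedron of such $v$ contains no line,
because the vectors $x$ span $\R^N$, and so it has a vertex $v^*$. This vertex
solves $N$ independent equations whose coefficients and right sides are $\pm1$.
Cramer's rule gives
\begin{equation}\label{eq:vstar}
f(x)\,v^{*\top}x\ge1\mbox{ for all }x,\qquad\|v^*\|_\infty\le N! .
\end{equation}

Let $k$ be the index at which the mosaic step stops, and let
$\mathcal E=\{f\ne g\}$. On $\mathcal E$ we have $f-g=2f=-2g$. Hence, for every
$v\in\R^N$,
\begin{equation}\label{eq:residual}
a^\top v=2\E(f\,v^\top x\,;\,\mathcal E)=-2\E(g\,v^\top x\,;\,\mathcal E).
\end{equation}

\step{1} We prove i). If $a=0$, then (\ref{eq:residual}) with $v=v^*$ gives
$\Pr(\mathcal E)=0$. Suppose that $a^\top w>0$. Rounding changes each coordinate
by at most $1/2$, so $|2^{-k}z^\top x-S_k|\le N/2$, and the difference is zero
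when $k=0$. Also $gS_k=|S_k|$.

If $k=0$, then (\ref{eq:residual}) gives $a^\top z\le0$, a contradiction. Thus
$k>0$, and the stopping rule gives $\Pr(|S_k|\le N)\le\epsilon/2$. Applying
(\ref{eq:residual}) to $v=2^{-k}z$,
\[
0>\E(g\,2^{-k}z^\top x\,;\,\mathcal E)
\ge\E(|S_k|\,;\,\mathcal E)-\frac N2\Pr(\mathcal E)
\ge N\Big\{\Pr(\mathcal E)-\frac\epsilon2\Big\}-\frac N2\Pr(\mathcal E).
\]
It follows that $\Pr(\mathcal E)<\epsilon$.

\step{2} We prove ii). A cut is returned only if $a\ne0$ and $a^\top w\le0$. For
$v\in\mathcal K$, (\ref{eq:residual}) gives $a^\top v\ge0$.

\step{3} We prove iii). We have $u^{(k_0)}=0$, so $S_{k_0}$ takes one value.
Consider an index $l<k_0$ that the step reaches. It did not stop at $l+1$, so
$\Pr(|S_{l+1}|\le N)>\epsilon/2$. Each coordinate of $u^{(l)}-2u^{(l+1)}$ is an
integer of absolute value at most $3/2$, hence at most $1$. Therefore
$|S_l-2S_{l+1}|\le N$ and
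\[
\Pr(|S_l|\le3N)>\epsilon/2 .
\]
The values of $S_l$ are integers of one parity, so at most $3N+1\le4N$ of them
lie in $[-3N,3N]$. One of these has probability at least $\epsilon/(8N)$. By
Theorem~\ref{thm:card}, $S_l$ takes at most $(8N/\epsilon)^{25}$ values. Every
other variable that is tabulated arises from some such $S_l$ by deleting terms,
which cannot increase the number of values. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

By (\ref{eq:vstar}), $\mathcal K$ contains the cube
$(v^*+[-1/N,1/N]^N)/(2N!)$. Its volume is therefore at least
$(N\cdot N!)^{-N}>2^{-2N^3}$.

By Lemma~\ref{lem:step} ii), every returned cut is a valid answer in the sense of
\S\ref{ssec:ellipsoid}, and it has $O(n^2)$ bits. If no halfspace were accepted,
the ellipsoid method would enclose $\mathcal K$ in a set of volume at most
$2^{-2N^3}$, which is impossible. Hence a halfspace is accepted after
polynomially many queries. Its error is at most $\epsilon$ by
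Lemma~\ref{lem:step} i).

Each query has bit length polynomial in $n$. So do $z$ and all values of the
$S_k$, and $k_0$ is polynomial in $n$. A mosaic step tabulates at most $k_0+1$
distributions in part ii) of Definition~\ref{def:step}, and $n$ more for
(\ref{eq:tile}). Each requires at most $n$ merges of lists of length at most
$(8N/\epsilon)^{25}$. All probabilities are multiples of $2^{-n}$. The total
number of bit operations is thus polynomial in $n$ and $1/\epsilon$. \qed

\subsection{Proof of Lemma~\ref{lem:margin}}

We show that the weighted sum is usually close to an integer combination of a
few generators, and then shrink the generators. Greedy selection of generators
is familiar from inverse Littlewood--Offord theory \citep{tv}. Step 2 uses the
stopping argument of \citet{hj}, and Step 4 is a linearity test in the spirit of
\citet{blr}.

Let $L=\log(1/\epsilon)$. Write $f=\sign(W)$, where $W=w^\top x$ never vanishes.
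Rescale $w$ so that
\begin{equation}\label{eq:quantile}
\Pr(|W|<1)\le\epsilon/2\le\Pr(|W|\le1).
\end{equation}
For a list $A=(a_1,\ldots,a_\ell)$ of reals, define
\[
Q(A)=\Big\{\sum_j\sigma_ja_j+e:\ \sigma_j\in\{-1,0,1\},\ |e|\le1\Big\}.
\]
This set is symmetric, contains $0$, and is unchanged when any $a_j$ is negated.

\step{1} We select the generators. Reveal the coordinates in rounds, starting
from $s=0$ and an empty list $A$. Given $(s,A)$, let $t\in\{s+1,\ldots,n\}$ be
the least index such that
\[
\Pr\Big\{\sum_{i=s+1}^{t'}w_ix_i\notin Q(A)\mbox{ for some }s<t'\le t\Big\}>\frac12 .
\]
If there is no such index, stop. Otherwise perform a round: reveal
$x_{s+1},\ldots,x_t$, append to $A$ the first of these partial sums that lies
outside $Q(A)$ if there is one, and set $s=t$. Let $\ell$ be the final length of
the list.

Each $a_j$ is the sum of $w_ix_i$ over an interval of indices, and these
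intervals are disjoint. Negating $x$ on one of them negates the corresponding
$a_j$ and changes none of the sets $Q(A)$, round endpoints or intervals. The cube
is thus partitioned into classes of size $2^\ell$. On a class, $W$ takes the
values $\mathrm{const}+\sum_j\pm a_j$.

Two such values differ by $2|\sum_j\sigma_ja_j|$ for some nonzero
$\sigma\in\{-1,0,1\}^\ell$. This exceeds $2$, since the last $a_j$ with
$\sigma_j\ne0$ lies outside $Q(a_1,\ldots,a_{j-1})$. So at most one point of each
class has $|W|\le1$, and (\ref{eq:quantile}) gives $\epsilon/2\le\E2^{-\ell}$.

Let $T$ be the smallest number of rounds performed on any $x$. Each of the first
$T$ rounds lengthens the list with conditional probability above $1/2$. Hence
$\E2^{-\ell}\le(3/4)^T$, which gives $T\le5L$.

Fix an outcome with exactly $T$ rounds. From now on, $A$ is its final list,
$Q=Q(A)$, and $t_1<\cdots<t_T$ are its round endpoints, all regarded as
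constants. Deleting these endpoints from $\{1,\ldots,n\}$ leaves at most $T+1$
intervals, which we call gaps. The sets $Q(A)$ only grow during the procedure. By
the minimality of each endpoint and by the stopping rule, on each gap all initial
partial sums of $w_ix_i$ lie in $Q$ with probability at least $1/2$.

\step{2} We raise this probability close to one. Write $kQ$ for the set of sums
of $k$ elements of $Q$, and fix a gap. On the event just described, every sum over
consecutive indices in the gap lies in $2Q$. In particular, $\pm w_i\in2Q$ for
each $i$ in the gap. Moreover, from any fixed starting index, the running sum
leaves $2Q$ before the gap ends with probability at most $1/2$.

Divide the gap into successive legs, ending a leg when its running sum first
leaves $2Q$. By independence, $k$ legs are completed with probability at most
$2^{-k}$. The sum over any leg, completed or not, lies in $4Q$. So the sum over
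the gap lies in $4kQ$ with probability at least $1-2^{-k}$.

Let $b\in\R^r$ list the elements of $A$ and $w_0,w_{t_1},\ldots,w_{t_T}$, so that
$r\le2T+1$. Put
\[
B=4k(T+1),\qquad\eta=(T+1)2^{-k}.
\]
By a union bound there is a set $G$ with $\Pr(G)\ge1-\eta$ on which we can fix a
representation
\begin{equation}\label{eq:cover}
W(x)=m(x)^\top b+e(x),\qquad m(x)\in\Z^r,\quad\|m(x)\|_\infty\le B,\quad|e(x)|\le B.
\end{equation}

\step{3} We shrink the generators. Let $[\,\cdot\,]$ denote truncation to the
interval from $-5B$ to $5B$. Consider all $b'\in\R^r$ such that
\begin{equation}\label{eq:clip}
[m^\top b']=[m^\top b]\quad\mbox{for all }m\in\Z^r\mbox{ with }\|m\|_\infty\le4B.
\end{equation}
Each condition is a linear equation or inequality in $b'$ whose right side has
absolute value at most $5B$. The solution set is a polyhedron containing $b$. It
contains no line, since the coordinate vectors are among the $m$. Take $b'$ to be
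a vertex. By Cramer's rule, $\|b'\|_\infty\le r!\,(5B)^r$.

Define $V(x)=m(x)^\top b'+e(x)$ on $G$, and $V(x)=0$ elsewhere. Then
\[
|V|\le M:=(5rB)^{r+1}.
\]
Let $x\in G$. If $|m(x)^\top b|<5B$, then $V(x)=W(x)$. Otherwise $V(x)$ and
$W(x)$ have the same sign, and both have absolute value at least $4B$. In either
case $fV\ge\min(|W|,1)$. By (\ref{eq:quantile}),
\begin{equation}\label{eq:hingeV}
\E(1-fV)_+\le\epsilon/2+\eta .
\end{equation}

\step{4} We show that $V$ is nearly affine. Draw $x$ and $y$ independently, and
exchange each of their coordinates independently with probability $1/2$ to obtain
$x'$ and $y'$. For a function $h$ on the cube, put
\[
\Delta h=h(x)+h(y)-h(x')-h(y').
\]
Then $\Delta W=0$. If all four points lie in $G$, then (\ref{eq:cover}) gives
$\|\Delta m\|_\infty\le4B$ and $|(\Delta m)^\top b|=|\Delta e|\le4B$. By
(\ref{eq:clip}), $(\Delta m)^\top b'=(\Delta m)^\top b$, and so $\Delta V=0$.
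Each of the four points is uniform, so $\E(\Delta V)^2\le64M^2\eta$.

Expand $V=\sum_J\hat V_Jx_J$, where $x_J=\prod_{i\in J}x_i$. The variables
$\Delta x_J$ are orthogonal, as one sees by negating a coordinate in all four
points. For nonempty $J$, expanding the square gives
$\E(\Delta x_J)^2=4-8\cdot2^{-|J|}$, which is at least $2$ when $|J|\ge2$. Let
$v^\top x$ be the part of $V$ of degree at most one. Then
\[
\E(V-v^\top x)^2\le32M^2\eta,\qquad\|v\|\le M .
\]
Together with (\ref{eq:hingeV}), this gives
\[
\E(1-f\,v^\top x)_+\le\epsilon/2+\eta+M\sqrt{32\eta}.
\]
Take $k=\lceil C_0L^2\rceil$. Then $\log M=O\{L\log(C_0L)\}$, whereas
$\log(1/\eta)\ge C_0L^2\log2-\log(5L+1)$. For a sufficiently large absolute
constant $C_0$, the right side above is at most $\epsilon$, and
$M=\Psi(\epsilon)^{O(1)}$. \qed

\subsection{Proof of Theorem~\ref{thm:stable}}

Apply Lemma~\ref{lem:margin} with $\epsilon/4$ to obtain $v$, so that
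$\|v\|\le\Psi(\epsilon)^{O(1)}$.

\step{1} We prove i). Since $|f-g|=f(f-g)\in[0,2]$, we have pointwise
\[
|f-g|\le(f-g)\,v^\top x+2(1-f\,v^\top x)_+ .
\]
Taking expectations gives $\E|f-g|\le\|v\|\,\|\chi(f)-\chi(g)\|+\epsilon/2$, which
is at most $\epsilon$ when $C$ is large.

\step{2} We prove ii). By Markov's inequality,
$\Pr(f\,v^\top x<1/2)\le\epsilon/2$. Let $\lambda^2=2N\log(4/\epsilon)$. Round
the coordinates of $\lambda v$ independently and without bias to adjacent
integers, obtaining $u$. For each fixed $x$, Hoeffding's inequality gives
\[
\Pr_u\big(|u^\top x-\lambda v^\top x|\ge\lambda/2\big)
\le2e^{-\lambda^2/(2N)}=\epsilon/2 .
\]
So some outcome $u$ has error at most $\epsilon$. Every outcome satisfies
$\|u\|\le\lambda\|v\|+\sqrt N$.

\step{3} We prove optimality. \citet{hastad} showed that there is a constant
$\gamma>0$ such that, for all large powers of two $n$, some halfspace $f$ on $n$
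variables has $\|u\|_\infty\ge n^{\gamma n}$ in every integer representation $u$.
Take $\epsilon=2^{-n-1}$, so that $\log\Psi(\epsilon)$ has order $n\log n$. Error
at most $\epsilon$ forces equality with $f$. Hence ii) fails for small $C$.

For i), let $b=\sum_x\pi(x)f(x)x$ be the point of least norm in the convex hull
of the vectors $f(x)x$, where $\pi$ is a probability mass function. By
(\ref{eq:vstar}), $b\ne0$, and by minimality, $f(x)b^\top x\ge\|b\|^2$ for all
$x$. Rounding $Nb/\|b\|^2$ therefore gives an integer representation of $f$, so
$N/\|b\|+1\ge n^{\gamma n}$. The function $g=(1-\pi)f$ satisfies
\[
\E|f-g|=2^{-n}>\epsilon,\qquad
\|\chi(f)-\chi(g)\|=2^{-n}\|b\|\le n^{-\gamma n/2}
\]
for large $n$. Hence i) also fails for small $C$. \qed

\subsection{Proof of Corollary~\ref{coro:sample}}

Estimate each coordinate of $c$ by an average of $\lceil10N/\delta^2\rceil$
observations. Then $\E\|\hat c-c\|^2\le\delta^2/10$, so
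$\|\hat c-c\|\le\delta$ with probability at least $0.9$. The algorithm quoted in
\S\ref{ssec:estimated} returns a truncated affine function $g$ with
$\|\chi(g)-c\|=O(\delta)$, with conditional probability at least $0.9$. For a
suitable $\delta=\Psi(\epsilon)^{-O(1)}$, Theorem~\ref{thm:stable} i) gives
$\E|f-g|\le\epsilon$. Finally, $\sign(g)$ is a halfspace, and
$\Pr\{f\ne\sign(g)\}\le\E|f-g|$. \qed

\end{document}
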